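# Stability of the elliptic Harnack inequality for the $p$-Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $1<p<\infty$ we characterize the elliptic Harnack inequality for $p$-harmonic functions by metric doubling and two capacity conditions. It follows that the inequality is stable under bounded perturbations and rough isometries of graphs and manifolds. This was known for $p=2$ by a theorem of Barlow and Murugan. We also obtain two-sided bounds for the $p$-Green function of a graph from the Harnack inequality alone. Finally, we answer the dumbbell problem of Barlow and Murugan negatively, and prove that a multiscale dumbbell condition does give a characterization.

## 1. Introduction

### 1.1 Previous results

Fischer [F] developed the qualitative theory of $p$-Green functions, capacity and criticality on graphs. It rests on a Harnack inequality whose constant depends on the finite set considered. A quantitative theory needs the scale-invariant elliptic Harnack inequality (EHI). The basic questions are when EHI holds, and whether it survives a bounded change of the coefficients.

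For $p=2$, stability was proved by Barlow and Murugan [BM], after work of Bass [Bs], and was extended in [BCM]. These proofs use linear potential theory.

For $p\ne2$, volume doubling and a Poincaré inequality are classical sufficient conditions [HS, KS], but they are not necessary. Yang [Y] showed that EHI together with prescribed two-sided capacity bounds is equivalent to Poincaré and cutoff Sobolev inequalities. He assumes volume doubling, annular connectivity or an annular Harnack inequality, and further analytic conditions. Eriksson-Bique [E] derived the cutoff Sobolev inequality from volume doubling, a Poincaré inequality and capacity upper bounds, and describes this as a first step towards a stability theory for all $p$. To my knowledge, stability of EHI itself was open for every $p\ne2$.

### 1.2 Setting

Fix $1<p<\infty$. Let $(X,d)$ be an unbounded proper geodesic space with a Radon measure $m$ of full support. The measure only supplies null sets: relations between functions hold a.e., and suprema and infima are essential. Balls are open, and $\lambda B(x,r)=B(x,\lambda r)$.

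A *$p$-energy* consists of a vector lattice $\mathcal F\subset L^\infty(m)$ containing the constants, and finite Borel measures $\mathcal E(f;\cdot)$ for $f\in\mathcal F$. We write $\mathcal E(f)=\mathcal E(f;X)$ and require the following.

- **(E1)** Each $\mathcal E(\cdot\,;S)^{1/p}$ is a seminorm, and $\mathcal E(\frac{f+g}2)<\frac12(\mathcal E(f)+\mathcal E(g))$ unless $f-g$ is constant.
- **(E2)** $\mathcal E(f;U)=0$ if $f$ is constant on the open set $U$.
- **(E3)** $\mathcal E(f\vee g;\cdot)+\mathcal E(f\wedge g;\cdot)=\mathcal E(f;\cdot)+\mathcal E(g;\cdot)$.
- **(E4)** If $f_n\to f$ boundedly a.e. and the energies are bounded, then $f\in\mathcal F$ and $\mathcal E(f)\le\liminf\mathcal E(f_n)$.
- **(E5)** For $K\subset U$ with $K$ compact and $U$ open, some $\varphi\in\mathcal F$ equals $1$ on $K$ and $0$ off $U$.

Examples are $\int_S|\nabla f|^p\,dm$ on complete connected noncompact Riemannian manifolds, and irreducible strongly local regular Dirichlet forms.

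A *graph* is always infinite and connected, with symmetric *controlled weights*: $\mu_{xy}\ge p_0\sum_z\mu_{xz}$ for $x\sim y$, where $p_0>0$. We regard its edges as unit intervals and put $\mathcal E(f;S)=\int_S\mu|f'|^p$.

A function $u\in\mathcal F$ is *harmonic* in a bounded measurable set $\Omega$ if $\mathcal E(u+\varphi)\ge\mathcal E(u)$ for all $\varphi\in\mathcal F$ vanishing off $\Omega$. Restricting to $\varphi\ge0$ defines *superharmonic* functions, and restricting to $\varphi\le0$ defines *subharmonic* ones.

**(EHI)** There is $C_H$ such that $\sup_Bu\le C_H\inf_Bu$ for every ball $B$ and every $u$ that is nonnegative and harmonic in $2B$.

Define
$$\operatorname{cap}(S,U)=\inf\{\mathcal E(\varphi):\varphi\ge1\text{ on }S,\ \varphi=0\text{ off }U\}.$$
For $B=B(x,r)$ put
$$c(B)=c(x,r)=\operatorname{cap}(B,2B),\qquad \rho(B)=\rho(x,r)=c(B)^{-1/(p-1)}.$$

### 1.3 Results

Consider three conditions.

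- **(MD)** Every ball is covered by a bounded number of balls of half its radius.
- **(CD)** For each $L\ge2$ there is $C_L$ such that $c(x,r)\le C_L\operatorname{cap}(B(y,r/L),B(y,Lr))$ whenever $d(x,y)\le Lr$.
- **(CP)** There are $A\ge2$ and $C$ such that, for all balls $B$ and all $f\in\mathcal F$,
$$\min\{\operatorname{cap}(\{f\le0\}\cap B,AB),\ \operatorname{cap}(\{f\ge1\}\cap B,AB)\}\le C\,\mathcal E(f;AB).$$

**Theorem A.** *EHI holds if and only if (MD), (CD) and (CP) hold. The constants depend only on each other and on $p$. On a manifold, EHI implies the Harnack inequality for $Q$-quasiminimizers of the $p$-energy, for every $Q$.*

Call a space *locally regular* if, for every $R_0$, the three conditions hold for radii $r\le R_0$, with constants depending on $R_0$. Graphs are locally regular, and so are manifolds with Ricci curvature bounded below. A *rough isometry* is a map $\Phi:X\to X'$ such that, for some $L$, the image is $L$-dense,
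$$L^{-1}d(x,y)-L\le d'(\Phi x,\Phi y)\le L\,d(x,y)+L,$$
and $c(x,1)\asymp c'(\Phi x,1)$. For these graphs and manifolds, the last condition is the usual comparability of the volumes of unit balls.

**Theorem B (stability).** *EHI is preserved*

1. *on passing to a bi-Lipschitz equivalent geodesic metric and a $p$-energy on $\mathcal F$ with comparable energy measures;*
2. *by rough isometries between locally regular spaces.*

On a graph, let $G^R_o$ vanish off $B(o,R)$ and solve
$$\sum_y\mu_{xy}|G^R_o(x)-G^R_o(y)|^{p-2}(G^R_o(x)-G^R_o(y))=1_{\{o\}}(x)$$
at the vertices of $B(o,R)$. The increasing limit $G_o$, when finite, is the Green function of [F] for zero potential and counting measure.

**Theorem C.** *On a graph satisfying EHI, for all vertices $o,x$,*
$$G_o(x)\asymp\sum_{k\ge0}\rho\big(o,2^k(1+d(o,x))\big).$$

Thus the energy is critical exactly when this series diverges. Otherwise $G_o$ vanishes at infinity, $G_x(y)\asymp G_y(x)$, and comparable weights have comparable Green functions.

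Barlow [Ba] asked whether EHI can be read off from conductances between balls. Let $\mathcal C(S,T;U)$ be the infimum of $\mathcal E(f;U)$ over all $f$ with $f=0$ on $S$ and $f=1$ on $T$. His *dumbbell condition*, with a fixed ratio $\varepsilon\le1/8$, is the following.

**(DB$_\varepsilon$)** For each ball $B(x_0,R)$, the numbers $\mathcal C(B(x,\varepsilon R),B(y,\varepsilon R);B(x_0,R))$ with $x,y\in B(x_0,R/2)$ and $d(x,y)\ge R/3$ are comparable, with a uniform constant.

Barlow and Murugan asked, for $p=2$, whether the dumbbell condition and (MD) imply EHI [BM, Problem 7.7]. To state a multiscale version, call $1,2,4,\dots$ *dyadic* and put $W(x,s,r)=\sum_{s\le2^k\le r}\rho(x,2^k)$.

**(TB)** There are $A_0\ge 2$ and $C$ such that, for dyadic $s,t\le r$ and $d(x,y)\le r$,
$$\mathcal C(B(x,s),B(y,t);B(x,A_0r))\ge C^{-1}\big(W(x,s,r)+W(y,t,r)\big)^{1-p}.$$

**Theorem D.**

1. *A graph satisfies EHI if and only if it satisfies (MD), (CD) and (TB).*
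2. *For every $p$ and $\varepsilon\in(0,1/8]$, some graph satisfies (MD) and (DB$_\varepsilon$) but not EHI.*

Theorem D appears to be new also for $p=2$. It does not settle the related question in [E], which assumes a lower bound for every ratio $\varepsilon$, with unspecified dependence on $\varepsilon$.

**Methods.** Lemma 3.2 replaces the symmetry of the linear Green function by a quadratic recursion. Section 4 is a De Giorgi iteration with capacity in place of measure, so no doubling measure has to be constructed. I use Maz'ya's truncation, Widman's hole filling, level selection in the style of Kilpeläinen–Malý, and the Krylov–Safonov growth argument. Harmonic replacement was used to prove Poincaré inequalities in [EK, Y]. Section 7 uses the Whitney blending idea of [E], and a bootstrap in the spirit of Kusuoka–Zhou and [M].

## 2. Basic facts

**Locality and layers.** By (E1) and (E2), $f$ and $g$ have the same energy measure on any open set where $f-g$ is constant. Write $f_{[s,t]}=(f\wedge t)\vee s$. By (E3), the energy measures of adjacent layers of $f$ add, and truncation does not increase the energy measure. Also $\mathcal E(f\vee g)\le\mathcal E(f)+\mathcal E(g)$, so capacity is subadditive. By (E1), only constants have zero energy.

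**Minimizers.** For $f\in\mathcal F$ and bounded $\Omega$, there is a unique energy minimizer $H_\Omega f$ among functions equal to $f$ off $\Omega$. To see this, truncate a minimizing sequence to $[\inf f,\sup f]$, pass to a.e. convergent convex combinations by Mazur's lemma, and use (E4).

In the same way, if $U$ is bounded and open and $\overline S\subset U$, then $\operatorname{cap}(S,U)$ is attained by a *potential* $P(S,U)$ with values in $[0,1]$. It is superharmonic in $U$ and harmonic in $U\setminus S$. In particular $c(B)>0$.

**Comparison.** Let $v$ be subharmonic and $u$ superharmonic in $\Omega$, with $v\le u$ off $\Omega$. Then $v\le u$. Indeed, $\mathcal E(u\vee v)\ge\mathcal E(u)$ and $\mathcal E(u\wedge v)\ge\mathcal E(v)$, and (E3) forces equality. Strict convexity then gives $u\vee v=u$. Hence $P(S,U)$ increases with $S$ and with $U$.

**Truncation.** If $u$ is subharmonic in $\Omega$, so is $u\vee l$. Indeed, a competitor $w\le u\vee l$ may be assumed to satisfy $w\ge l$. Then
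$$\mathcal E(u)\le\mathcal E(w\wedge u)=\mathcal E(w)+\mathcal E(u)-\mathcal E(u\vee l).$$

**Chains.** Under EHI, let $u\ge0$ be harmonic in the $2\delta$-neighbourhood of a geodesic from $z$ to $y$. Then
$$\sup_{B(z,\delta)}u\le C_H^{\,2+d(z,y)/\delta}\inf_{B(y,\delta)}u.\tag{2.1}$$
The same chaining shows that the factor $2$ in EHI can be replaced by any factor greater than $1$.

**Graphs.** Harmonic functions are linear on edges and satisfy the discrete equation at vertices. Suppose $u\ge0$ is harmonic in a star $B(v,s)$ with $s\le1$. Its outgoing slopes are at least $-u(v)/s$, hence at most $p_0^{-1/(p-1)}u(v)/s$. So EHI is automatic at bounded scales, and our EHI is equivalent to the usual discrete one.

## 3. EHI implies the three conditions

Assume EHI throughout this section.

**Lemma 3.1.** *(CP) holds with $A=3$.*

*Proof.* We may assume $0\le f\le1$. Let $h=H_{2B}f$. Then $f-h$ vanishes off $2B$ and $\mathcal E(h;3B)\le\mathcal E(f;3B)$. Hence $\mathcal E(f-h)\le2^p\mathcal E(f;3B)$.

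If $\inf_Bh\ge1/(2C_H)$, then $2C_H(h-f)\ge1$ on $\{f\le0\}\cap B$. Otherwise $\sup_Bh\le1/2$, and $2(f-h)\ge1$ on $\{f\ge1\}\cap B$. ∎

**Lemma 3.2.** *For each $L$ there is $\gamma_L>0$ such that $P(B(x,s),B(x,R))\ge\gamma_L$ on $B(x,R-s)$ whenever $R/L\le s<R$.*

*Proof.* We first show that, for $\ell=d(x,y)>0$,
$$P(B(x,\ell/8),B(y,2\ell))\ge\gamma\quad\text{on }B(y,\ell/4),\tag{3.1}$$
with $\gamma=\gamma(C_H)\in(0,1)$. Rescale so that $\ell=1$.

The function $\psi(z)=d(z,x)-d(z,y)+1$ is $2$-Lipschitz. It does not decrease as $z$ moves along a geodesic towards $y$. For $0<s<t\le1/16$ put
$$D_s=B(y,1+s),\quad K_s=D_s\cap\{\psi<s\},\quad u_{s,t}=P(K_s,D_t),\quad q(s,t)=\sup_{B(y,1/4)}u_{s,t}.$$
Note that $B(x,s/2)\subset K_s\subset B(x,2s)$.

*Step 1: a quadratic inequality.* Let $s<t<s'<t'\le 1/16$ have gaps at least $\delta$. A geodesic from $z\in D_t\setminus K_t$ to $y$ stays in $D_t\cap\{\psi\ge t\}$. So its $\delta/2$-neighbourhood lies in $D_{t'}\setminus K_s$, where $u_{s,t'}$ is harmonic. Since $u_{s,t}\le u_{s,t'}\le u_{s',t'}$, (2.1) gives
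$$M:=\sup_{X\setminus K_t}u_{s,t}\le C^{1/\delta}q(s',t').$$

The function $v=u_{s,t}\wedge M$ equals $u_{s,t}$ off $K_t$, and so on a neighbourhood of the closure of $D_t\setminus K_{s'}$. By locality, $v$ is harmonic in $D_t\setminus K_{s'}$. Off that set $v\le Mu_{s',t'}$, and by comparison this holds everywhere. On $B(y,1/4)$ we obtain
$$q(s,t)\le C^{1/\delta}q(s',t')^2.\tag{3.2}$$

*Step 2: $q(s,t)>0$.* Suppose not. Let $b=B(x,s/2)$, $\Omega=B(y,1-s/16)$ and $h=H_\Omega u_{s,t}$. Then $0\le h\le u_{s,t}$, so $h=0$ on $\Omega$ by (2.1). Also $h=1$ on $b\setminus\Omega$.

Thus $h\wedge\frac12=h/2$ and $h\vee\frac12=(h+1)/2$ on $b$. By (E3), $\mathcal E(h;b)=2^{1-p}\mathcal E(h;b)$, so this energy is zero. Hence $h$ is harmonic in $\frac12b$. But it takes each of the values $0$ and $1$ on a nonempty open subset of $\frac14b$, contradicting EHI.

*Step 3: iteration.* Put $s_j=(1+1/j)/32$ and $q_j=q(s_{2j},s_{2j-1})$. By (3.2), $\log q_{j+1}\le Cj^2+2\log q_j$. Therefore
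$$2^{-j}\log q_{j+1}\le\log q_1+C\sum_{i\ge1}i^22^{-i}.$$
The left side tends to $0$, because $1\ge q_j\ge q(1/64,1/32)>0$. So $q_1$ is bounded below in terms of $C_H$. Now EHI on $B(y,1/4)$ and monotonicity of potentials give (3.1).

By (3.1) and comparison, a nonnegative function that is superharmonic in $B(z,6r)$ and at least $1$ on $B(z,r)$ is at least $\gamma$ on $B(z,2r)$. Apply this repeatedly, with $r=s/6$, along geodesics from $x$. ∎

**Lemma 3.3.** *(MD) and (CD) hold.*

*Proof.* Put $\kappa(z,s)=\operatorname{cap}(B(z,s),B(z,12s))$. Let $s,s'\in[R/L,R/100]$, and let $z_1,\dots,z_n$ be $24s$-separated points at distance $R$ from $x$. Let $z_i'$ lie on a geodesic from $z_i$ to $x$, at distance $3s$ from $z_i$.

The potential $u=P(B(x,s'),B(x,R-s))$ vanishes on $B(z_i,s)$, and is at least $\gamma_L$ on $B(z_i',s)$. Lemma 3.2 also shows that $P(B(z_i',s),B(z_i,12s))\ge\gamma_5$ on $B(z_i,s)$. Hence
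$$\operatorname{cap}(B(z_i',s),B(z_i,12s))\gtrsim\kappa(z_i,s).$$
Lemma 3.1 on $B(z_i,4s)$ now gives $\kappa(z_i,s)\lesssim_L\mathcal E(u;B(z_i,12s))$. These balls are disjoint, so
$$\sum_i\kappa(z_i,s)\lesssim_L\operatorname{cap}(B(x,s'),B(x,R/2))\le\kappa(x,s').\tag{3.3}$$
Taking $n=1$ and exchanging the two points, we get
$$\kappa(z,s)\asymp_L\kappa(x,s')\asymp_L\operatorname{cap}(B(x,s'),B(x,R/2))\quad\text{if }d(x,z)=R.\tag{3.4}$$

Now (3.3) bounds $n$. Every point of $B(x,2r)\setminus B(x,r)$ is within $r/2$ of the sphere of radius $r$ or $3r/2$ about $x$. Covering these two spheres gives (MD).

For (CD), choose $z$ with $d(x,z)=200Lr$. Cover $B(x,r)$ by boundedly many balls $B(x_i,r/12)$ centred in it. Subadditivity and (3.4) give
$$c(x,r)\le\sum_i\kappa(x_i,r/12)\lesssim_L\kappa(z,r)\lesssim_L\operatorname{cap}(B(y,r/L),B(y,Lr)).\qquad∎$$

## 4. The three conditions imply EHI

Assume (MD), (CD) and (CP). By (CD), $\operatorname{cap}(B(y,s),B(y,t))\asymp c(x,r)$ whenever $s\asymp t\asymp r$, $t\ge2s$ and $d(x,y)\lesssim r$. Define
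$$\theta_B(S)=\operatorname{cap}(S\cap B,AB)/\operatorname{cap}(B,AB).$$
This set function is subadditive, and $\theta_B(X)=1$. For $s<t$, (CP) says
$$\min\{\theta_B(f\le s),\theta_B(f\ge t)\}\lesssim\frac{\mathcal E(f_{[s,t]};AB)}{(t-s)^p\,c(B)}.\tag{4.1}$$

Call $a$ a *median* of $f$ on $B$ if the nonincreasing function $t\mapsto\theta_B(f\ge t)-\theta_B(f\le t)$ is nonnegative for $t<a$ and nonpositive for $t>a$. Medians exist and lie in $[\inf_Bf,\sup_Bf]$. If $a$ is a median of $f$, then $a_{[s,t]}$ is a median of $f_{[s,t]}$.

**Lemma 4.1.** *If $a$ is a median of $f$ on $B$, there is $g\ge0$ in $\mathcal F$ with*
$$|f-a|\le g\text{ on }B,\qquad g=0\text{ off }AB,\qquad\mathcal E(g)\lesssim\mathcal E(f;AB).\tag{4.2}$$
*In particular, if $v\ge0$ and $\theta_B(v>0)\le1/2$, then $0$ is a median of $v$, and $\theta_B(v\ge t)\lesssim t^{-p}\mathcal E(v;AB)/c(B)$ for $t>0$.*

*Proof.* Let $v=(f-a)_+$ and $P_k=P(\{v\ge2^k\}\cap B,AB)$. Since $a$ is a median, (CP) gives
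$$2^{kp}\mathcal E(P_k)\lesssim\mathcal E(v_{[2^{k-1},2^k]};AB).$$
The function $\sup_{k\in\mathbb Z}2^{k+1}P_k$ dominates $v$ on $B$. By (E3) and (E4), its energy is $\lesssim\mathcal E(v;AB)$. Treat $(a-f)_+$ in the same way and add the two functions. ∎

Conversely, if every $f$ admits some $a$ and $g$ satisfying (4.2), then (CP) holds. Indeed, $2g\ge1$ on $\{f\ge1\}\cap B$ or on $\{f\le0\}\cap B$.

**Lemma 4.2.** *Let $B$ have radius $r$, and let $b\subset B$ be a ball of radius $s\in[r/L,r]$. Then $\theta_b(S)\lesssim_L\theta_B(S)$. Consequently, for some $\alpha$, we have $\theta_b(S)\lesssim(r/s)^\alpha\theta_B(S)$ whenever $b$ is centred in $\frac12B$ and $s\le r/2$.*

*Proof.* Apply (4.1) on $b$ to $\varphi=P(S\cap B,AB)$, with levels $1/2$ and $1$. If the minimum is $\theta_b(\varphi\ge1)$, we are done. Otherwise $\varphi'=P(\{\varphi\le1/2\}\cap b,Ab)$ has energy $\lesssim\mathcal E(\varphi)$. The function $2\varphi\vee\varphi'$ is at least $1$ on $b$ and vanishes off $2AB$. By (CD), $\mathcal E(\varphi)\gtrsim_Lc(B)$, so $\theta_B(S)\gtrsim_L1\ge\theta_b(S)$.

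The last assertion follows by repeatedly halving the radius. ∎

Write $u\in DG^+(\Omega)$ if, for a fixed $Q$, every $v=(u-l)_+$ with $l\in\mathbb R$ has the following two properties.

- **(S1)** $\mathcal E(v;B)\le Q\,\mathcal E(w;B)$ if $B\subset\Omega$, $0\le w\le v$, and $w=v$ off a compact subset of $B$.
- **(S2)** $\mathcal E(v;B)\le Q(\sup_{3B}v)^pc(B)$ if $3B\subset\Omega$.

Write $u\in DG^-(\Omega)$ if $-u\in DG^+(\Omega)$. Constants below may depend on $Q$.

Subharmonic functions belong to $DG^+$ with $Q=1$. Property (S1) follows from Section 2. For (S2), put $t=\sup_{3B}v$ and $\zeta=t(1-P(B,2B))$. By locality, $\tilde v=v\wedge t$ is subharmonic in $2B$, so $\mathcal E(\tilde v)\le\mathcal E(\tilde v\wedge\zeta)$. Then (E3) gives $\mathcal E(\tilde v\vee\zeta)\le t^pc(B)$, and $\tilde v\vee\zeta=v$ on $B$.

On a manifold, a $Q$-quasiminimizer satisfies
$$\int_{\{\varphi\ne0\}}|\nabla u|^p\le Q\int_{\{\varphi\ne0\}}|\nabla(u+\varphi)|^p$$
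for compactly supported $\varphi$. It is locally bounded by the classical local theory, so after shrinking the domain we may take it in $\mathcal F$. The choice $\varphi=w-v$ gives (S1), and $\varphi=-(v-\zeta)_+1_{3B}$ gives (S2). So quasiminimizers belong to both classes.

**Lemma 4.3 (energy decay).** *For each $\eta>0$ there is $\delta>0$ with the following property. If $v\ge0$ satisfies (S1) in $B$ and $\theta_B(v>0)\le\delta$, then $\mathcal E(v;\frac12B)\le\eta\,\mathcal E(v;B)$.*

*Proof.* Let $B=B(x,r)$. Take $n$ disjoint open annuli of width $r/(2n)$ in $B\setminus\frac12B$. One of them, $T$, satisfies $\mathcal E(v;T)\le\mathcal E(v;B)/n$. Let $\sigma$ be its middle radius, and put
$$s=\frac r{8n(A+1)},\qquad\Sigma=\{|d(x,\cdot)-\sigma|<s\}.$$
Cover $\Sigma$ by balls $b_i$ of radius $s$ centred at a maximal $s$-separated subset of $\Sigma$. The balls $Ab_i$ are compactly contained in $T$, and their overlap is bounded independently of $n$.

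If $\delta$ is small in terms of $n$, Lemma 4.2 gives $\theta_{b_i}(v>0)\le1/2$. Let $g$ be the maximum of the majorants of $v$ on the balls $b_i$ given by Lemma 4.1. Then $g\ge v$ on $\Sigma$ and $\mathcal E(g)\lesssim\mathcal E(v;T)$.

Let $w=0$ on $B(x,\sigma)$ and $w=(v-g)_+$ elsewhere. This function is in $\mathcal F$, since it equals
$$(v-g)_+\wedge(\sup v)\big(1-P(B(x,\sigma),B(x,\sigma+s))\big).$$
Apply (S1) on the ball bounded by the outer sphere of $T$. By locality,
$$\mathcal E(v;\tfrac12B)\le Q\,\mathcal E((v-g)_+;T)\lesssim\mathcal E(v;B)/n.$$
Take $n$ large. ∎

**Lemma 4.4.** *There is $\delta_0>0$ such that, if $u\in DG^+(B)$ and $\theta_B(u>0)\le\delta_0$, then*
$$\sup_{\frac12B}u\lesssim\big(\mathcal E(u_+;B)/c(B)\big)^{1/p}.$$

*Proof.* Let $B$ have radius $r$, and fix $e>\mathcal E(u_+;B)$. For $z\in\frac12B$ put $B_k=B(z,(2A)^{-k}r/2)$. Choose $N$ so that $c(B_k)\ge N^{-k-1}c(B)$, and so that $\frac12B$ is covered by $N^{k+1}$ such balls with varying $z$. Put $\eta=2^{-p}/N$ and take $\delta$ from Lemma 4.3. Decrease $\delta\le1/2$ so that $\theta_{B_k}(S)\le\delta$ implies $\theta_{B_{k+1}}(S)\le1/2$.

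Set $l_0=0$ and $l_{k+1}=l_k+C_12^{-k}(e/c(B))^{1/p}$. We claim that, for $C_1$ large and $\delta_0$ small,
$$\theta_{B_k}(u>l_k)\le\delta,\qquad\mathcal E((u-l_k)_+;B_k)\le\eta^ke.$$
For $k=0$ use Lemma 4.2. If the claim holds for $k$, then Lemma 4.3 gives $\mathcal E((u-l_k)_+;AB_{k+1})\le\eta^{k+1}e$. Lemma 4.1 then gives
$$\theta_{B_{k+1}}(u>l_{k+1})\lesssim C_1^{-p}2^{kp}\eta^{k+1}N^{k+2}\lesssim C_1^{-p}.$$
This proves the claim.

The limit $l_\infty=2C_1(e/c(B))^{1/p}$ does not depend on $z$. For $v=(u-l_\infty)_+$, covering gives $\mathcal E(v;\frac12B)\le N^{k+1}\eta^ke\to0$. Given $z$, take $k$ with $AB_k\subset\frac12B$. The majorant of $v$ on $B_k$ from Lemma 4.1 has zero energy, and so is zero. Thus $v=0$ on $\frac12B$. Let $e\downarrow\mathcal E(u_+;B)$. ∎

**Lemma 4.5 (growth).** *For each $\delta>0$ there is $\gamma\in(0,1)$ with the following property. If $u\in DG^-(3AB)$ is nonnegative on $3AB$ and $\theta_B(u\ge1)\ge\delta$, then $u\ge\gamma$ on $\frac14B$.*

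*Proof.* Let $f_k=2^ku_{[2^{-k},2^{1-k}]}-1$ and $f=f_1+\dots+f_n$. By (S2), $\mathcal E(f_k;AB)\lesssim c(B)$. Up to additive constants, the $f_k$ are the unit layers of $f$. Hence $\mathcal E(f;AB)\lesssim n\,c(B)$.

We have $f=n$ on $\{u\ge1\}$ and $f=0$ on $\{u\le2^{-n}\}$. For $n$ large in terms of $\delta$, (4.1) therefore gives $\theta_B(u\le2^{-n})\lesssim n^{1-p}$.

Put $w=1-2^nu$. By (S2), $\mathcal E(w_+;B)\lesssim c(B)$. Given $\eta$, Lemmas 4.2–4.4 yield $\sup_{\frac14B}w\lesssim\eta^{1/p}$ once $n$ is large. Choose $\eta$ so that this bound is at most $1/2$. Then $u\ge2^{-n-1}$ on $\frac14B$. ∎

**Lemma 4.6.** *Let $B=B(x,r)$, $u\in DG^+(2B)$ and $\lambda,\beta>0$. Suppose that $\theta_b(u>\lambda(r/s)^\beta)\le1/2$ for all $b=B(z,s)$ with $z\in\frac32B$ and $s\le r$. Then $\sup_Bu\lesssim_\beta\lambda$.*

*Proof.* Put $M(\sigma)=\sup_{B(x,\sigma)}u_+$. For $r\le\sigma<\sigma'\le3r/2$, let $s=(\sigma'-\sigma)/(3A)$ and $t=\lambda(r/s)^\beta$. If $M(\sigma')>t$, apply Lemma 4.5 with $\delta=1/2$ to $(M(\sigma')-u)/(M(\sigma')-t)$, on each $B(z,s)$ with $z\in B(x,\sigma)$. This gives
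$$M(\sigma)\le(1-\gamma)M(\sigma')+\lambda(r/s)^\beta,$$
which is trivial if $M(\sigma')\le t$. Iterate from $\sigma=r$ with increments $r/(4j^2)$. Since $u$ is bounded, $M(r)\lesssim_\beta\lambda\sum_j(1-\gamma)^{j-1}j^{2\beta}$. ∎

**Proof of Theorem A.** Necessity was proved in Section 3. For sufficiency, let $B$ have radius $r$, and let $u\in DG^+(80AB)\cap DG^-(80AB)$ be nonnegative on $80AB$.

Suppose that $\theta_b(u>t)>1/2$ for some $t>0$ and a ball $b=B(z,s)$ as in Lemma 4.6. By Lemma 4.5, $u\gtrsim t$ on $\frac14b$. Next, if $u\ge t'$ on a concentric ball $b'$ of radius less than $3r$, then $\theta_{8b'}(u\ge t')\gtrsim1$ by (CD), and so $u\gtrsim t'$ on $2b'$. Doubling until the ball contains $B$, we obtain $\inf_Bu\gtrsim(s/r)^\beta t$ for a fixed $\beta$.

Thus Lemma 4.6 applies with any $\lambda>C\inf_Bu$, and $\sup_Bu\lesssim\inf_Bu$. Chaining replaces $80A$ by $2$. ∎

## 5. Stability

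**Proof of Theorem B(1).** Comparable energy measures give comparable capacities. A bi-Lipschitz change of metric preserves (MD), and it preserves (CP) with a larger $A$. It preserves (CD) by subadditivity, after covering a ball by boundedly many smaller balls. Apply Theorem A. ∎

For part (2) we use two observations.

*Nearby medians.* Let $B,B'$ have radii comparable to $r$ and distance $\lesssim r$, and let $a,a'$ be medians of $f$ on them. If (CD) and (CP) hold at scales comparable to $r$, then
$$|a-a'|^pc(B)\lesssim\mathcal E(f;CB).\tag{5.1}$$
Indeed, let $\tilde a$ be a median on a comparable ball containing both. The majorants of Lemma 4.1 satisfy $|a-\tilde a|\le g+\tilde g$ on $B$. So $|a-\tilde a|^pc(B)\lesssim\mathcal E(g+\tilde g)$ by (CD). The same argument applies to $a'$.

*Gluing.* Let $b_i$ be balls, and write $i\sim j$ if $3b_i$ meets $3b_j$. Suppose that each $i$ has boundedly many such $j$, all with $c(b_j)\asymp c(b_i)$. Put
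$$\varphi_i=P(b_i,2b_i),\qquad\chi_i=\max_{j\le i}\varphi_j-\max_{j<i}\varphi_j,$$
where an empty maximum is $0$. Then $0\le\chi_i\le\varphi_i$, $\mathcal E(\chi_i)\lesssim c(b_i)$, and $\sum\chi_i=1$ on $\bigcup b_i$. For $F=\sum a_j\chi_j$ and $d_i=\max_{j\sim i}|a_i-a_j|$, it follows that
$$|F-a_i|\le d_i\text{ on }b_i,\qquad\mathcal E(F;b_i)\lesssim d_i^p\,c(b_i).\tag{5.2}$$
We use such sums only on bounded sets, so they may be taken finite.

**Proof of Theorem B(2).** A rough inverse is also a rough isometry, so we may assume that $X'$ satisfies EHI. By local regularity, it suffices to verify the three conditions on $X$ for large radii. Condition (MD) transfers directly.

Take a maximal $1$-separated set $\{x_i\}\subset X$. For a large constant $\ell$, the balls $b_i=B(x_i,\ell)$ cover $X$ and the balls $b_i'=B(\Phi x_i,\ell)$ cover $X'$. Fixed dilates of either family have bounded overlap, and $c(b_i)\asymp c'(b_i')$.

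For $f$ on $X$, let $a_i$ be medians on $b_i$ and put $Tf=\sum a_i\chi_i'$. Define $T'$ symmetrically. By (5.1) and (5.2),
$$\mathcal E'(Tf;b_i')\lesssim d_i^p\,c(b_i)\lesssim\mathcal E(f;Cb_i),\tag{5.3}$$
and likewise for $T'$.

For large $s$, each of these maps sends a cutoff function for a pair $B(y,s)\subset B(y,t)$ to a cutoff function for a corresponding pair of radii $s/C$ and $Ct$. The energy grows by at most a constant factor. Together with (MD), subadditivity and (CD) on $X'$, this gives, for $r$ large in terms of $L$ and $d(x,y)\le Lr$,
$$c(x,r)\lesssim c'(\Phi x,r)\lesssim_L\operatorname{cap}(B(y,r/L),B(y,Lr)).$$

Finally, take a large ball $B\subset X$ and let $I=\{i:b_i\cap B\ne\emptyset\}$. Choose a ball $B'$ of comparable radius containing all $b_i'$ with $i\in I$. Lemma 4.1 on $X'$ gives $a$ and $g'$ with $|Tf-a|\le g'$ on $B'$. Let $g_i$ be the majorant of $|f-a_i|$ on $b_i$, and let $d_i'$ be the differences in (5.2) for $T'g'$. On $b_i$, for $i\in I$,
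$$|f-a|\le g_i+|a_i-a|\le g_i+d_i+\inf_{b_i'}g'\le g_i+d_i+d_i'+T'g'.$$
So the function
$$g=T'g'+\max_{i\in I}\big(g_i+(d_i+d_i')\varphi_i\big)$$
dominates $|f-a|$ on $B$. It vanishes off $CB$, and $\mathcal E(g)\lesssim\mathcal E(f;CB)$ by (5.3) and bounded overlap. This is (4.2), so (CP) holds. ∎

## 6. Proof of Theorem C

Let $R$ be dyadic and $u=G_o^R$. Then
$$\int\mu|u'|^{p-2}u'\varphi'=\varphi(o)\quad\text{for all }\varphi\in\mathcal F\text{ vanishing off }B(o,R).\tag{6.1}$$
Testing with layers of $u$ gives $\mathcal E(u_{[s,t]})\le t-s$.

Fix a dyadic $C_0\ge24A$. For dyadic $r\le R/C_0$, let $u^*(r)$ and $u_*(r)$ be the maximum and minimum of $u$ on $\{r\le d(o,\cdot)\le2r\}$. By the maximum principle, $u\ge u_*(r)$ on $B(o,r)$ and $u\le u^*(r)$ off it. Write $\rho(r)=\rho(o,r)$ and $B=B(o,8r)$.

*Oscillation.* Let $a$ be a median of $u$ on $B$. By (4.1),
$$\theta_B(|u-a|\ge t)\lesssim(\rho(r)/t)^{p-1}.$$
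Apply Lemmas 4.2 and 4.6 to $\pm(u-a)$ on balls of radius $r/4$ centred in the annulus. This gives
$$u^*(r)-u_*(r)\le C_2\,\rho(r).\tag{6.2}$$

*Upper bound.* The test function $(u/u_*(r))\wedge1$ shows that $\operatorname{cap}(B(o,r),B(o,R))\le u_*(r)^{1-p}$. By (CD), $u_*(R/C_0)\lesssim\rho(R)$. Consecutive annuli intersect, so summing (6.2) gives $u^*(r)\lesssim W(o,r,R)$.

*Lower bound.* For $2^k<R$, test (6.1) with $P(B(o,2^k),B(o,2^{k+1}))$. By Hölder's inequality, $u$ has energy at least $\rho(2^k)$ on the annulus between these balls. Hence
$$W(o,r,R/2)\le\mathcal E(u\wedge u^*(r))\le u^*(r).$$

It remains to show that $u_*(r)\gtrsim M:=u^*(r)$. If $M\ge2C_2\rho(r)$, this follows from (6.2). Otherwise, test (6.1) with $\varphi=P(\{u\ge M/2\}\cap B,AB)$. We have $\varphi(o)=1$, and $\varphi'=0$ where $u>M$. So $1\le M^{(p-1)/p}\mathcal E(\varphi)^{1/p}$. Thus $\theta_B(u\ge M/2)\gtrsim1$, and Lemma 4.5 gives $u_*(r)\gtrsim M$.

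At the pole, $0\le u(o)-u(y)\le\mu_{oy}^{-1/(p-1)}\lesssim\rho(1)$ for $y\sim o$. Let $R\to\infty$ and use (CD). ∎

## 7. Proof of Theorem D(1)

### Necessity

Assume EHI. Let $0\le f\le1$ equal $0$ on $B(x,s)$ and $1$ on $B(y,t)$. List the balls
$$B(x,s),B(x,2s),\dots,B(x,r),B(y,r),\dots,B(y,t)$$
as $B_0,\dots,B_n$. Let $a_k$ be medians of $f$ on them, and put $a_k^*=\max_{j\le k}a_j$. The intervals $I_k=[a_k^*,a_{k+1}^*]$ tile $[0,1]$, and the endpoints of $I_k$ are medians of the layer $f_{I_k}$ on $B_k$ and $B_{k+1}$.

Apply (5.1) to each layer and sum. This gives $\sum_k|I_k|^pc(B_k)\lesssim\mathcal E(f;B(x,Cr))$. Since $\sum|I_k|=1$, Hölder's inequality yields (TB).

### Sufficiency

Assume (MD), (CD) and (TB). We will specify $A_2$, depending only on $A_0$, and we put $A_1=A_2+10$.

Fix $n$. Let $M\ge1$ be the least constant with the following property. For every $f$ and every ball $B$ of dyadic radius at most $2^n$, there are $a$ and $g\ge0$ with
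$$|f-a|\le g\text{ on }B,\qquad g=0\text{ off }2B,\qquad\mathcal E(g)\le M\,\mathcal E(f;A_1B).\tag{7.1}$$
For bounded radii we can take $a$ to be the value at the centre and $g=(\operatorname{osc}_Bf)P(B,2B)$. Controlled weights then give $\mathcal E(g)\lesssim\mathcal E(f;B)$. Thus $M<\infty$, and it suffices to bound $M$ independently of $n$.

Let $\eta$ be a small negative power of $2$. Implied constants below do not depend on $\eta$ or $n$. By (CD), there is $K=K(\eta)\ge1$ such that $W(z,1\vee\eta r,r)\le K\rho(B)$ whenever $B$ has dyadic radius $r$ and $z\in B$. Fix $f$.

**Step 1: flattening $f$ on a small ball.** We claim that for every $B=B(x,r)$ of dyadic radius $r\le2^n$ there are a ball $b=B(z,s)$, with $z\in B$ and $s\le r$ dyadic, a number $a(B)$, and a function $h_B$ vanishing off $3B$, such that $f-h_B=a(B)$ on $b$ and
$$W(z,s,r)\lesssim K\rho(B),\qquad\mathcal E(h_B)\lesssim(1+\eta MK^{1-p})\,\mathcal E(f;4B).\tag{7.2}$$

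Once $b$ is chosen, we take $a,g$ from (7.1) on $b$, and set $a(B)=a$ and $h_B=(-g)\vee((f-a)\wedge g)$. Then $\mathcal E(h_B)\le2\mathcal E(g)+\mathcal E(f;3b)$. For unit balls we use the explicit choice above, which involves no factor $M$.

If $r<1/\eta$, take $b=B(x,1)$. In particular, $a(B(x,1))=f(x)$.

Otherwise, for $z\in B$ let $s(z)$ be the largest dyadic $s\le\eta r$ with $W(z,s,r)\ge K\rho(B)$. Put $s(z)=1$ if there is none. By (CD), $W(z,s(z),r)\lesssim K\rho(B)$. If $s(z)=1$ for some $z$, take $b=B(z,1)$.

In the remaining case, $W(z,s(z),r)\asymp K\rho(B)$ for all $z\in B$. The series law
$$\operatorname{cap}(B(z,s),B(z,2r))\le W(z,s,r)^{1-p}$$
follows by averaging the potentials $P(B(z,2^k),B(z,2^{k+1}))$ with weights $\rho(z,2^k)$. With (CD), it gives
$$\operatorname{cap}(B(z,3A_1s(z)),3B)\lesssim K^{1-p}c(B).$$

Choose $\sigma\in[r/4,r/2]$ so that the $A_1\eta r$-neighbourhood of the shell $\Sigma=\{\sigma\le d(x,\cdot)\le\sigma+\eta r\}$ carries $f$-energy $\lesssim\eta\,\mathcal E(f;B)$. By compactness and Vitali's lemma, there are $N$ disjoint balls $A_1b_i$, with $b_i=B(z_i,s(z_i))$ and $z_i\in\Sigma$, whose triples cover $\Sigma$.

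The maximum of the potentials of these triples equals $1$ on $\Sigma$. Setting it equal to $1$ inside the shell does not increase its energy. Hence
$$c(B)\lesssim\operatorname{cap}(\tfrac14B,3B)\lesssim NK^{1-p}c(B).$$
So $N\gtrsim K^{p-1}$, and some $i$ satisfies $\mathcal E(f;A_1b_i)\lesssim\eta K^{1-p}\mathcal E(f;B)$. Taking $b=b_i$ proves the claim.

**Step 2: comparing the constants.** Call two such balls $B(x,r)$ and $B(x',r')$ *neighbours* if $r/2\le r'\le2r$ and $d(x,x')\le10r$. Take a third ball $B''$ of radius $r$, centred at distance $100r$ from $x$.

The function $f-h_B-h_{B''}$ equals $a(B)$ and $a(B'')$ on the two selected small balls. Apply (TB) at scale $256r$ and use (7.2). Do the same for $B'$ and $B''$. The result is
$$|a(B)-a(B')|^pc(B)\lesssim M'\,\mathcal E(f;A_2B),\qquad M'=K^{p-1}+\eta M,\tag{7.3}$$
where $A_2$ depends only on $A_0$.

**Step 3: Whitney extension.** Let $B$ have dyadic radius $r\le2^n$. We may assume that $r$ exceeds a large constant. For $z\in4B$, let $t(z)$ be the largest dyadic number not exceeding $1\vee\frac{d(z,B)}{100A_2}$. Choose a maximal disjoint family of balls $B(z_i,t(z_i)/4)$, and put $b_i=B(z_i,t(z_i))$.

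The balls $b_i$ cover $4B$, and those that meet $B$ have radius $1$. The balls $A_2b_i$ have bounded overlap and lie in $A_1B$. If $i\sim j$, then $b_i$ and $b_j$ are neighbours.

Put $a_i=a(b_i)-a(B)$ if $d(z_i,B)<r/4$, and $a_i=0$ otherwise. Define $F$ and $d_i$ as in (5.2). If $d(z_i,B)<r/8$, then (7.3) gives $d_i^pc(b_i)\lesssim M'\mathcal E(f;A_2b_i)$. There are boundedly many other indices. Their balls, and the neighbours of those balls, are joined to $B$ by chains of neighbours of bounded length. Therefore
$$\sum_id_i^p\,c(b_i)\lesssim M'\,\mathcal E(f;A_1B).$$
By (5.2), the function
$$g=|F|+\max_{b_i\cap B\ne\emptyset}(\operatorname{osc}_{b_i}f+d_i)\varphi_i$$
dominates $|f-a(B)|$ on $B$. It vanishes off $2B$ and has energy $\lesssim M'\mathcal E(f;A_1B)$.

We conclude that $M\le C(K(\eta)^{p-1}+\eta M)$. Choosing $C\eta\le1/2$ bounds $M$ independently of $n$. So (CP) holds, and Theorem A gives EHI. ∎

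## 8. Proof of Theorem D(2)

The idea is to add bridges at every scale. They connect all the balls tested by (DB$_\varepsilon$), but are almost insulated from the rest of the graph.

Fix an integer $L\ge20/\varepsilon$ and put $K=1000L$. We will choose $\tau\in(0,1)$ depending on $p$ and $L$.

### Construction

We construct graphs $\Gamma_n$ whose edges are labelled *solid* or *gap*. Each has a family of finite connected subgraphs, called *pieces*, with the following properties.

- **(P1)** Degrees are at most $8$. The ratio of the weights of adjacent edges is $\tau^i$ for an integer $|i|\le2$.
- **(P2)** Each vertex lies in at most six pieces. Pieces have diameter between $1$ and $21L$. Each ball of radius $L$ about a vertex lies in a piece.
- **(P3)** Any two edges $e,e'$ of a piece are joined within it by a path whose weights are at least $\tau\min(\mu_e,\mu_{e'})$.

Let $\Gamma_0=\mathbb Z$, with solid edges of weight $1$ and pieces $[(i-2)L,(i+2)L]$. Given $\Gamma_n$, form $\Gamma_{n+1}$ as follows.

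1. Subdivide each edge $e$ into $K$ solid unit edges of weight $\mu_e$. If $e$ is a gap, turn one middle edge into a gap of weight $\tau\mu_e$. Call the result the *core*.
2. For each piece $Y$ of $\Gamma_n$, add a disjoint copy $Y^*$ of its subdivision. All edges of $Y^*$ are solid, and those over $e$ have weight $\tau^2\mu_e$.
3. For each edge $e$ of $Y$, join each new core vertex inside $e$ to its copy in $Y^*$ by a gap of weight $\tau^2\mu_e$. Call these edges *ties*.

The natural projection $\pi$ onto the core is a $1$-Lipschitz retraction. Every vertex is within distance $2$ of the core, and within distance $3$ of its projection.

The new pieces are the subgraphs induced on the sets $\pi^{-1}(I)$, where $I$ is one of the following closed balls in the core:

- the star of radius $10L$ about an old vertex;
- the interval of radius $2L$ about a vertex whose distance from the old vertices is a multiple of $L$ and at least $5L$.

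Each core vertex lies in at most one star and five intervals, and each core ball of radius $L$ lies in one of these sets. This gives (P2). Old vertices receive no ties, and new core vertices receive at most six. This gives (P1). For (P3), descend to the core along a tie and move inside $I$. The weights are constant on each leg of a star, and they vary by at most a factor $\tau$ on an interval.

The vertices of $\Gamma_k$ form a $K^j$-dense subset of $\Gamma_{k+j}$, with distances multiplied by $K^j$. Since degrees are bounded, $\Gamma_n$ satisfies (MD) uniformly at scales up to $K^n$.

### Extending functions

For a finitely supported $f$ on the vertices of $\Gamma_k$, let $S(f)$ and $J(f)$ be its energies on solid edges and on gaps. Extend it to a function $f^{(1)}$ on $\Gamma_{k+1}$ as follows.

- On a subdivided solid edge, interpolate linearly.
- On a subdivided gap, make the whole jump across the middle gap.
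- On $Y^*$, use the constant $f(v_Y)$, where $v_Y$ is an endpoint of a heaviest edge of $Y$.

By (P3), each tie to $Y^*$ has energy at most $C(p,L)\,\tau\,\mathcal E(f;Y)$. So for $\tau$ small,
$$S(f^{(1)})=K^{1-p}S(f),\qquad J(f^{(1)})\le\tfrac14K^{1-p}\big(S(f)+J(f)\big).$$
Fix such a $\tau$. Iterating the extension gives
$$\mathcal E(f^{(j)})\le K^{j(1-p)}\big(2S(f)+4^{-j}J(f)\big).\tag{8.1}$$
By (P2), the extension is also local:
$$f\equiv a\text{ on }B(v,\sigma)\quad\Longrightarrow\quad f^{(j)}\equiv a\text{ on }B\big(v,K^j(\sigma-30L)\big).\tag{8.2}$$

### The dumbbell condition

For bounded $R$, (DB$_\varepsilon$) follows from (P1). Let $KL/2\le R\le K^{n-2}$, and let $x_0,x,y\in\Gamma_n$ be as in (DB$_\varepsilon$). Choose $j\ge1$ with $L/2\le R/K^j<KL/2$, and put $k=n-j$. Let $\mu$ be the weight of an edge of $\Gamma_k$ nearest to $x_0$. Only boundedly many edges of $\Gamma_k$ and $\Gamma_{k+1}$ lie within distance $2R$ of $x_0$, measured in $\Gamma_n$, and their weights are comparable to $\mu$.

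*Lower bound.* Each of $x,x_0,y$ is within $3K^j$ of a core vertex of $\Gamma_k$. Join these three vertices, in this order, by core geodesics. By (P2), the resulting path lies in the subdivision of one piece $Y$ of $\Gamma_{k-1}$. Its copy in $Y^*$ is solid, so it keeps its weights under all later subdivisions.

In $\Gamma_n$, this copy has length at most $2R$ and lies in $B(x_0,R)$. Its ends are within $6K^j<\varepsilon R$ of $x$ and $y$. Hence the dumbbell conductance is $\gtrsim\mu R^{1-p}$.

*Upper bound.* Let $f$ be the indicator of the vertices of $\Gamma_{k+1}$ lying in $B(y,R/6)$. By (8.2), $f^{(j-1)}$ equals $1$ on $B(y,\varepsilon R)$ and $0$ on $B(x,\varepsilon R)$. By (8.1), its energy is $\lesssim\mu R^{1-p}$.

Thus (DB$_\varepsilon$) holds uniformly at these scales.

### Failure of EHI

Let $j\ge3$ and $k=n-j\ge1$. Let $f$ be the indicator of one of the copies $Y^*$ added in forming $\Gamma_k$. Only ties leave $Y^*$, so $S(f)=0$.

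Take an edge $e$ of $Y^*$. Let $e'$ be a middle edge of its subdivision in $\Gamma_{k+1}$, and let $z$ be the midpoint of $e'$ in $\Gamma_{k+2}$. In every piece of $\Gamma_{k+1}$ containing $e'$, the heaviest edges lie on $e$, where $f^{(1)}=1$. Hence $f^{(2)}=1$ on $B(z,K/3)$.

Put $r=K^{j-2}$. By (8.2), $f^{(j)}$ equals $1$ on $B(z,r)$ and vanishes off $B(z,Cr)$, with $C$ independent of $j$ and $n$. By (8.1),
$$\operatorname{cap}(B(z,r),B(z,Cr))\lesssim4^{-j}\mu_e\,r^{1-p}\lesssim4^{-j}c(z,r).\tag{8.3}$$
The last inequality holds because the subdivided solid edge $e$ passes through $z$ and crosses the annulus. Every point of $\Gamma_n$ is within $CK^j$ of such a point $z$.

Finally, root each $\Gamma_n$ at a vertex, and rescale its weights so that one edge at the root has weight $1$. By (P1) and a diagonal argument, there is a subsequence along which, for each radius, the rooted weighted balls are eventually identical. The limit is an infinite connected graph with controlled weights. It satisfies (MD) and (DB$_\varepsilon$), and it contains the configuration (8.3) for every $j\ge3$. So (CD) fails, and by Theorem A so does EHI. ∎
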